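\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Core}{\operatorname{Core}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ep}{\epsilon}

\title{Convergence of simple triangulations of arbitrary genus\\ to the Brownian surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for each fixed $g\geq 1$, a uniform simple triangulation of the closed orientable surface of genus $g$ with $2n$ faces converges in the scaling limit to the Brownian surface of genus $g$, in the Gromov-Hausdorff-Prokhorov topology. The same holds for loopless and for unconstrained triangulations, and when the constraints are imposed only on the universal cover. On the torus, this confirms that the subsequential limits of essentially simple triangulations obtained by Beffara, Huynh, and L\'ev\^eque are all equal in law to the Brownian torus. The proof prunes an unconstrained triangulation down to a core of random size, and then removes the randomness of the size by means of Wiener's Tauberian theorem.
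\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

A \emph{triangulation} of a closed orientable surface is a graph embedded in the surface whose faces are disks with three sides, viewed up to orientation-preserving homeomorphism. It is \emph{simple} if it has no loops or multiple edges. In positive genus, the simple triangulations are exactly the simplicial complexes homeomorphic to the surface. A large uniform triangulation is expected to approximate a random metric space which depends on the surface, but not on whether loops and multiple edges are allowed.

On the sphere this is known. Le Gall~\cite{LG13} and Miermont~\cite{Mie13} proved that uniform quadrangulations converge to the \emph{Brownian map}, and~\cite{LG13} also covers unconstrained triangulations. Addario-Berry and Albenque~\cite{ABA17} treated simple triangulations, using a bijection with decorated trees which is specific to that class. Triangulations of polygons are treated in~\cite{AHS20}.

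In positive genus, Bettinelli and Miermont~\cite{BM22} proved that uniform bipartite quadrangulations converge to a limit called the \emph{Brownian surface}. Less is known for triangulations. The closest earlier result is due to Beffara, Huynh, and L\'ev\^eque~\cite{BHL19}. They consider triangulations of the torus which are \emph{essentially simple}, meaning that their lift to the universal cover is simple, and prove that Gromov-Hausdorff scaling limits exist along subsequences. The conjecture that these limits agree with the limit of quadrangulations is recorded in~\cite[Section~1.1]{BM22}. The approach of~\cite{BHL19} rests on a bijection for the torus, and we are not aware of even a tightness result for simple triangulations of genus $g\geq2$.

The goal of this paper is to prove this conjecture, in every genus and for each of the usual classes of triangulations (Theorems~\ref{thm-core} and~\ref{thm-fixed}). We use no tree encoding of simple triangulations.

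Our strategy comes from the work of Gwynne and Miller~\cite{GM19} on quadrangulations with simple boundary. They prune the dangling parts of an unconstrained map and observe that the remaining \emph{core} is a sample from the constrained model, with a random value of its parameter. The core has the same scaling limit as the whole map, because the limit has no room for macroscopic dangling parts. They then pass from the random parameter to a deterministic one by removing a further negligible region from the constrained model, so that what is left can be compared with the core.

In~\cite{GM19} the parameter is the perimeter, and the further region is removed by peeling. Here the parameter is the area, and we remove the interiors of all separating triangles. Unconstrained, loopless, and simple triangulations all reduce in this way to a uniform \emph{irreducible} triangulation. Its size has $3/2$-stable fluctuations of order $n^{2/3}$, with a different scale in each of the three cases. The Fourier transform of a stable density has no zeros, so Wiener's Tauberian theorem lets us pass from any one of these three averages to the others.

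Several parts of this argument have precedents for planar maps. Stable laws for core sizes are studied in~\cite{BFSS01}. Maps and graphs are compared metrically with their cores in~\cite{ABW17,AHS20,AFL23}. Other ways of passing from random to fixed sizes are the restriction method of~\cite{BCFS25} and the Tauberian approach of Fleurat~\cite{Fle25}, which uses couplings in which the maps grow with their size. We need no such coupling. See also Stufler~\cite{Stu26} for recent non-bijective scaling limit results for planar maps. Our treatment of unconstrained triangulations combines the scheme decomposition of~\cite{CMS09,Cha09,Bet10} with Le Gall's re-rooting argument~\cite[Section~8]{LG13}, whose use in higher genus is proposed in~\cite{BM22}.

\subsection{Preliminary definitions}

Throughout the paper we fix $g\geq1$ and let $\Sigma$ be the closed oriented surface of genus $g$. Its universal cover is homeomorphic to the plane.

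\subsubsection{Triangulations and their cores}

The \emph{size} $|T|$ of a triangulation $T$ of $\Sigma$ is half its number of faces. Thus $T$ has $3|T|$ edges and $|T|+2-2g$ vertices. Write $\widetilde T$ for its lift to the plane. We consider four nested classes.
\begin{itemize}
\item $\cT^1$ consists of all triangulations of $\Sigma$.
\item $\cT^2$ consists of the \emph{essentially loopless} ones, for which $\widetilde T$ has no loops.
\item $\cT^3$ consists of the \emph{essentially simple} ones, for which $\widetilde T$ has no loops or multiple edges.
\item $\cT^4$ consists of the \emph{irreducible} ones, for which in addition each $3$-cycle of $\widetilde T$ bounds a face.
\end{itemize}
A triangulation is \emph{rooted} if it has a distinguished oriented edge. We let $T^i_n$ be a uniform rooted element of $\cT^i$ of size $n$. Once the root is forgotten, $\PP[T^i_n=T]$ is proportional to $1/|\Aut T|$.

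Removing the interiors of the loops, then of the $2$-cycles, then of the $3$-cycles of $\widetilde T$ gives triangulations $\Core_j(T)\in\cT^j$ for $j=2,3,4$. The precise definition is in Section~\ref{sec-cores}. We set $\Core_1(T)=T$.

Let $d_T$ be the graph distance and $\mu_T$ the uniform probability measure on the vertex set $V(T)$. For $\lambda>0$, write
\[
[T]_\lambda:=(V(T),\lambda d_T,\mu_T).
\]
We equip the set of compact metric measure spaces with the Gromov-Hausdorff-Prokhorov (GHP) distance. This is the infimum, over isometric embeddings of two spaces into a third, of the maximum of the Hausdorff distance between the spaces and the Prokhorov distance between the measures.

\subsubsection{The Brownian surface}
\label{sec-surface}

A \emph{scheme} is a map of genus $g$ with one face and all degrees at least $3$, rooted at a corner. There are finitely many schemes. A scheme has at most $6g-3$ edges, with equality if and only if it is cubic. Let $p_\sigma$ be the centered Gaussian density of variance $\sigma$. Let $q_r(t)=r(2\pi t^3)^{-1/2}e^{-r^2/(2t)}$ be the density of the hitting time of $-r$ by standard Brownian motion.

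Sample a cubic scheme $\fs$, edge lengths $\sigma_e>0$, and real vertex labels $y_v$ vanishing at the root, with joint density proportional to
\begin{equation}\label{eqn-density}
q_{2|\sigma|}(1)\prod_e p_{\sigma_e}(y_{e^+}-y_{e^-}),\qquad |\sigma|:=\sum_e\sigma_e,
\end{equation}
where $e^\pm$ are the endpoints of $e$. Extend $y$ to a function $Y$ on the resulting metric graph by independent Brownian bridges along the edges. Let $\gamma$, defined on $[0,2|\sigma|]$, be the path which goes around the face at unit speed starting from the root.

Given these objects, let $X$ be a Brownian motion conditioned to first hit $-2|\sigma|$ at time $1$, and set $I_t=-\min_{[0,t]}X$ and $H=X+I$. Given all of the above, let $W$ be the continuous centered Gaussian process with $\EE[W_sW_t]=\min_{[s,t]}H$. The \emph{label process} is $Z_t:=Y(\gamma(I_t))+W_t$. For $0\leq s\leq t\leq1$, set
\[
D^\circ(s,t)=D^\circ(t,s):=Z_s+Z_t-2\max\Big\{\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big\},
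\]
and write $s\approx t$ if
\begin{equation}\label{eqn-glue}
X_s=X_t=\min_{[s,t]}X\qquad\text{or}\qquad \big(H_s=H_t=0\ \text{ and }\ \gamma(I_s)=\gamma(I_t)\big).
\end{equation}
Let $D^*$ be the largest pseudometric which is at most $D^\circ$ and vanishes whenever $s\approx t$. The \emph{Brownian surface} $\fS$ is the quotient $[0,1]/\{D^*=0\}$, with the metric $D^*$ and the image of Lebesgue measure. This measure has full support, since the quotient map is continuous and onto.

By~\cite[Theorem~1.1 and Section~6]{BM22}, $\fS$ is the GHP limit in law of uniform rooted bipartite quadrangulations of genus $g$ with $n$ faces, with distances multiplied by $(9/(8n))^{1/4}$. In the bijection of~\cite{CMS09}, the labels give distances to a uniform vertex, and by~\cite{Bet10} the rescaled label function converges to $Z$, up to a cyclic shift of time. Computing the limiting distance between two uniform vertices in these two ways gives
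\begin{equation}\label{eqn-reroot}
D^*(U,U')\overset{d}{=}Z_U-\min Z,
\end{equation}
where $U,U'$ are independent uniform times in $[0,1]$, independent of everything else.

\subsection{Main results}

\subsubsection{Joint convergence of an unconstrained triangulation and its cores}

Our first result says that pruning does not change the scaling limit, although each of the three pruning steps removes about half of the remaining vertices.

\begin{thm}\label{thm-core}
Let $\lambda_n=(3/n)^{1/4}$. As $n\to\infty$,
\[
\big([\Core_j(T^1_n)]_{\lambda_n}\big)_{j=1,2,3,4}\to(\fS,\fS,\fS,\fS)
\]
in law with respect to the GHP topology. Moreover, $n^{-1}|\Core_j(T^1_n)|\to2^{1-j}$ in probability.
\end{thm}

\subsubsection{Scaling limit of simple and loopless triangulations of fixed size}

The cores in Theorem~\ref{thm-core} have random sizes. Our main result concerns deterministic sizes.

\begin{thm}\label{thm-fixed}
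Let $T_n$ be uniform among the rooted simple triangulations of genus $g$ with $2n$ faces, or among the rooted essentially simple ones. Then
\[
\Big(V(T_n),\Big(\frac{3}{4n}\Big)^{1/4}d_{T_n},\mu_{T_n}\Big)\to\fS
\]
in law with respect to the GHP topology. The same holds for loopless and for essentially loopless triangulations, with $3/(2n)$ in place of $3/(4n)$.
\end{thm}

\begin{remark}
Bijective work on the torus often restricts the position of the root. Theorem~\ref{thm-fixed} is unchanged if the root is chosen on the irreducible core. Indeed, this reweights the law by $n^{-1}|\Core_4(T_n)|$, which is at most $1$ and which we show tends to a positive constant in probability. For irreducible triangulations themselves we obtain convergence only along random sizes.
\end{remark}

\subsection{Notational conventions}

We write $a\preceq b$ or $a=O(b)$ if $|a|\leq Cb$ for a constant $C$, and $a\sim b$ if $a/b\to1$. The letter $c$ denotes positive constants which may change from line to line. All constants may depend on $g$. The \emph{systole} $\sys(T)$ is the smallest length of a non-contractible closed walk in $T$. We set
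\begin{equation}\label{eqn-b}
(\rho_1,\rho_2,\rho_3,\rho_4):=\Big(\frac1{12\sqrt3},\frac2{27},\frac{27}{256},\frac4{27}\Big),\qquad
b_i(n):=\sum_{T\in\cT^i,\,|T|=n}\frac{\rho_i^n}{|\Aut T|},\qquad \beta:=\frac{5g-7}{2}.
\end{equation}
Note that $\beta\geq-1$.

\subsection{Outline}

In Section~\ref{sec-mobiles} we prove that unconstrained triangulations converge to $\fS$. This is the only section which uses an encoding by labeled maps. In Section~\ref{sec-pruning} we define the cores and express the laws of their sizes in terms of random walks. In Section~\ref{sec-tauber} we prove the Tauberian statement which compares different random sizes. In Section~\ref{sec-conclusion} we show that a triangulation is close to its core, and we prove the two theorems: the first by going down the chain of cores, the second by coming back up.

\section{Unconstrained triangulations via the Bouttier-Di Francesco-Guitter bijection}
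\label{sec-mobiles}

The purpose of this section is to prove the following.

\begin{prop}\label{prop-general}
We have $[T^1_n]_{\lambda_n}\to\fS$ in law. Moreover, $b_1(n)\sim cn^\beta$ and $\PP[\sys(T^1_n)\leq2]\to0$.
\end{prop}

The asymptotics of $b_1(n)$ are due to Gao~\cite{Gao91}, and will also come out of our computation. After recalling the bijection in Section~\ref{sec-bdg}, we show in Sections~\ref{sec-decomp} and~\ref{sec-encoding} that the encoding functions have the same limit as for quadrangulations. We identify the limiting metric in Section~\ref{sec-metric}.

\subsection{The bijection for triangulations}
\label{sec-bdg}

\begin{defn}
A \emph{mobile} is a one-face map of genus $g$ with white and black vertices, in which each black vertex has degree $3$. It carries labels $\ell$, which lie in $\mathbb Z$ on white vertices and in $\mathbb Z+\frac12$ on edges and black vertices. An edge has the same label as each of its black endpoints, and its label differs by $\pm\frac12$ from that of each white endpoint. We call this difference the \emph{sign} of the half-edge. Labels are considered up to a common integer shift.
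\end{defn}

Let $T$ be a triangulation with at least two vertices and a marked vertex $v_*$, and label the vertices by their distance to $v_*$. Call an edge or a face \emph{flat} if all of its vertices have the same label. A face which is not flat has exactly one flat side, and exactly one corner which is followed clockwise by a smaller label. Put a black vertex in each flat face. Across each flat edge with label $j$, draw a new edge with label $j+\frac12$. On each side, it ends at the black vertex if the face is flat, and at the corner just described otherwise.

The following is the bijection of~\cite{BDG04}, extended to higher genus in~\cite{Cha09}. We have specialized it to triangulations and erased the degree-two vertices which usually stand for the non-flat faces.

\begin{prop}[\cite{BDG04,Cha09}]\label{prop-bdg}
For $n\geq2g$, this construction is a bijection from vertex-marked triangulations of size $n$ to mobiles with $n+1-2g$ white vertices, and it preserves automorphism groups. The white vertices are the vertices of $T$ other than $v_*$, and the following hold.
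\begin{enumerate}
\item $d_T(v,v_*)=\ell(v)-\min\ell+1$, where the minimum is over white vertices.
\item Take two corners of the mobile at white vertices $v,v'$. Let $\ell_0$ be the smallest label of a white corner on either one of the two closed arcs of the face between them. Then $d_T(v,v')\leq\ell(v)+\ell(v')-2\ell_0+2$.
\end{enumerate}
\end{prop}

We also note that if $v$ and $v'$ are joined in the mobile by a path of $j$ edges whose inner vertices are black, then $d_T(v,v')\leq j+1$. This is because the path runs through $j+1$ consecutively adjacent triangles.

\subsection{Decomposing a mobile along its scheme}
\label{sec-decomp}

We record the labels through the signs and give weight $\rho_1$ to each white vertex.

We begin with the planar parts of a mobile. A \emph{white tree} is a white vertex with a finite sequence of branches attached to it, each with a sign. A \emph{branch} is an edge ending either in a sign and a white tree, or in a black vertex with two branches. The total weights $A$ of white trees and $B$ of branches form the smallest positive solution of $A=\rho_1/(1-2B)$ and $B=2A+B^2$. Hence
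\[
A=\frac1{12},\qquad 1-2B=\frac1{\sqrt3},\qquad B(1-B)=\frac16 .
\]
Normalize the weights to get probability laws on white trees and on branches.

The \emph{crown} of a branch is the part which comes before its first white vertices. It is a binary Galton-Watson tree with branching probability $B<1/2$. So its size has an exponential tail, and it has $(1-B)/(1-2B)$ leaves on average. In a white tree, define the \emph{children} of a white vertex to be the leaves of the crowns attached to it. The white vertices then form a Galton-Watson tree. Since $1-2B=\sqrt{1-8A}$, its offspring generating function is $\sqrt{(1-8A)/(1-8As)}=(3-2s)^{-1/2}$, with mean $1$ and variance $3$. The label increment from a parent to a child is a sum of two independent signs, so it is centered with variance $1/2$.

Let $\tau_k$ be the total number of white vertices in $k$ independent white trees. Kemperman's formula says that $\PP[\tau_k=t]$ is $k/t$ times the probability that $t$ offspring variables sum to $t-k$. By~\cite[Lemma~2.1]{Jan06}, the latter probability is $O(t^{-1/2}e^{-ck^2/t})$. Together with the local limit theorem, this gives
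\begin{equation}\label{eqn-tau}
\PP[\tau_k=t]\preceq kt^{-3/2}e^{-ck^2/t}\preceq k^{-2},\qquad
n\PP[\tau_k=t]\to q_r(u)\quad\text{if }\frac{k}{\sqrt{3n}}\to r>0,\ \frac tn\to u>0 .
\end{equation}

Now take a mobile and delete vertices of degree one until none is left. Call the remaining vertices \emph{links} if their remaining degree is two, and \emph{nodes} otherwise. Suppressing the links and choosing a root corner gives a scheme $\fs$. Let $m_e\geq0$ be the number of links on the edge $e$ of $\fs$, and let $|m|=\sum_em_e$. The mobile is assembled from the following parts.
\begin{itemize}
\item A white link carries two signs and one white tree on each side, the two trees sharing their root. Its total weight is $4A^2/\rho_1=1/\sqrt3$.
\item A black link carries one branch, on one of its two sides. Its total weight is $2B=1-1/\sqrt3$.
\item A node of degree $d$ is white, with $d$ signs and $d$ white trees, or, if $d=3$, may be black. Its total weight is finite and depends only on $d$.
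\end{itemize}
The weights of a link add up to $1$. Let $\PP_{\fs,m}$ be the law under which all links and nodes are sampled independently from their normalized weights. Let $E_{\rm lab}$ be the event that the label increments sum to zero around every cycle, so that the signs define labels. Let $E_n$ be the event that there are $n+1-2g$ white vertices. The total weight of the mobiles with this many white vertices and with data $(\fs,m)$ is
\begin{equation}\label{eqn-w}
w_n(\fs,m)=c_\fs\,\PP_{\fs,m}[E_{\rm lab}\cap E_n],
\end{equation}
where $c_\fs>0$ is the same for all cubic schemes. If $\fs$ has $e(\fs)$ edges, a mobile has $2e(\fs)/|\Aut|$ distinct rootings. Therefore
\begin{equation}\label{eqn-count}
(n+2-2g)\,\rho_1^{1-2g}\,b_1(n)=\sum_{\fs,m}\frac{w_n(\fs,m)}{2e(\fs)} .
\end{equation}
To sample the mobile of $T^1_n$ with a uniform marked vertex, we choose $(\fs,m)$ proportionally to the terms of this sum and then sample from $\PP_{\fs,m}[\,\cdot\mid E_{\rm lab}\cap E_n]$.

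The \emph{skeleton} consists of the nodes, the links, and the crowns attached to black links, with their signs. Going around the face, we meet a sequence of white trees rooted on the skeleton. Let $K$ be their number. Under $\PP_{\fs,m}$ they are i.i.d.\ given the skeleton. Each link contributes at least one tree, and only white links and nodes are roots of several trees. Hence
\begin{equation}\label{eqn-K}
K\geq|m|\qquad\text{and}\qquad E_n=\{\tau_K=n+1-2g+J\},\quad 0\leq J\leq|m|+O(1),
\end{equation}
where $J$ is determined by the skeleton. Distinct links contribute distinct white vertices, so $E_n$ is empty unless $|m|\leq n$.

Finally, the label increment across a link is symmetric and aperiodic on $\{-1,0,1\}$. Its variance, and the mean number of trees which a link contributes to a given side, are respectively
\begin{equation}\label{eqn-link}
\frac1{2\sqrt3}\qquad\text{and}\qquad\frac1{\sqrt3}+B\,\frac{1-B}{1-2B}=\frac{\sqrt3}2 .
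\end{equation}

\subsection{Convergence of the encoding functions}
\label{sec-encoding}

Consider the mobile of $T^1_n$ with a uniform marked vertex, with labels shifted so that the root node has label $0$ or $\frac12$. View its $K$ white trees as Galton-Watson trees on their white vertices, and let $v_0,\dots,v_M$ be the concatenation of their contour sequences. For $t\in[0,1]$ and $i=\lfloor Mt\rfloor$, set
\[
H^n_t:=\frac{\text{generation of }v_i}{2\sqrt{n/3}},\qquad
I^n_t:=\frac{\text{index of the tree visited at step }i}{\sqrt{3n}},\qquad
Z^n_t:=\lambda_n\ell(v_i).
\]
Also let $R_n:=\max_id_{T^1_n}(v_i,v_{i+1})$.

\begin{lem}\label{lem-encoding}
We have $b_1(n)\sim cn^\beta$. The mobiles can be coupled with the objects of Section~\ref{sec-surface} so that a.s.\ the following hold.
\begin{enumerate}
\item $(H^n,I^n,Z^n)\to(H,I,Z)$ uniformly.
\item Suppose that $\gamma$ visits the same point of a closed edge of $\fs$ from its two sides at times $r$ and $r'$. Then there are two trees with indices $(r+o(1))\sqrt{3n}$ and $(r'+o(1))\sqrt{3n}$ which have the same root.
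\item $\lambda_nR_n\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: an upper bound.} Fix a spanning tree of $\fs$, and let $\mathcal E$ be the set of the $2g$ other edges. Given the rest of the skeleton, $E_{\rm lab}$ prescribes the sum of the increments across the links of each $e\in\mathcal E$. This has probability $O((1+m_e)^{-1/2})$, independently for each $e$. By~\eqref{eqn-tau} and~\eqref{eqn-K}, the conditional probability of $E_n$ given the skeleton is $O(n^{-1}e^{-c|m|^2/n})$. Thus
\begin{equation}\label{eqn-dom}
w_n(\fs,m)\preceq n^{-1}e^{-c|m|^2/n}\prod_{e\in\mathcal E}(1+m_e)^{-1/2}.
\end{equation}
The sum over $m$ is $O(n^{(e(\fs)-g)/2-1})$. This is $O(n^{\beta+1})$ for cubic schemes and $O(n^{\beta+1/2})$ for the others. Moreover, the terms in which some $m_e/\sqrt n$ lies outside $[\ep,1/\ep]$ contribute at most $\delta(\ep)n^{\beta+1}$ for large $n$, where $\delta(\ep)\to0$ as $\ep\to0$.

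\emph{Step 2: the skeleton.} Let $\fs$ be cubic and suppose that $m_e/(2\sqrt n)\to\sigma_e\in(0,\infty)$ for each $e$. By~\eqref{eqn-link}, the sum of the increments along $e$, multiplied by $\lambda_n$, has variance tending to $\sigma_e$. Given the colors and signs at the nodes, the label of each non-root node ranges over a translate of $\mathbb Z$. Sum over these labels and apply the local limit theorem on each edge. We get
\[
\PP_{\fs,m}[E_{\rm lab}]\sim\lambda_n^{2g}\int\prod_ep_{\sigma_e}(y_{e^+}-y_{e^-})\,dy .
\]
Large values of $y$ are negligible here, since the rescaled increments along the spanning tree are tight and each edge of $\mathcal E$ contributes a factor $O(\lambda_n)$. For the same reason, given $E_{\rm lab}$ the rescaled node labels converge to the law with density proportional to the integrand. By the invariance principle for random walk bridges~\cite{Lig68}, the labels along the edges converge jointly to Brownian bridges.

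Let $G$ be the following event: for every $e$, each side of $e$, and every $j\leq m_e$, the first $j$ links contribute $\frac{\sqrt3}2j$ trees to that side, up to an error of at most $n^{1/3}$. The contributions are i.i.d.\ with exponential tails, so $\PP_{\fs,m}[G^c]$ decays faster than any power of $n$. On $G$, each side of $e$ carries $(\sigma_e+o(1))\sqrt{3n}$ trees. By~\eqref{eqn-tau} and~\eqref{eqn-K}, the conditional probability of $E_n$ given the skeleton is then $(1+o(1))n^{-1}q_{2|\sigma|}(1)$, uniformly on $G$. So conditioning on $E_n$ does not change the limiting law of the labels on the skeleton, and
\[
w_n(\fs,m)\sim c\,n^{-1-g/2}\,q_{2|\sigma|}(1)\int\prod_ep_{\sigma_e}(y_{e^+}-y_{e^-})\,dy .
\]
Step 1 allows us to sum this over $m$. From~\eqref{eqn-count} we get $b_1(n)\sim cn^\beta$. We also find that the scheme, the lengths $m_e/(2\sqrt n)$, and the rescaled labels along the edges converge in law to $(\fs,\sigma,Y)$, as defined from~\eqref{eqn-density}.

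\emph{Step 3: the trees.} Let $W^n_t$ be $\lambda_n$ times the difference between the label of $v_{\lfloor Mt\rfloor}$ and that of the root of its tree. First consider an infinite i.i.d.\ sequence of white trees, with $2n$ in place of $M$. The offspring law is critical with exponential moments, and the label increments are bounded and centered given the number of children. So the invariance principle for spatial Galton-Watson forests~\cite{Mie08} applies; see~\cite{JM05} for the passage from depth-first to contour order. With offspring variance $3$ and increment variance $1/2$, it says that $(H^n,I^n,W^n)$ converges locally uniformly in law to the triple $(H,I,W)$ built from an unconditioned standard Brownian motion.

In the mobile, given the skeleton, we have $K\sim r\sqrt{3n}$ trees with $r=2|\sigma|$, conditioned on $\tau_K=t$ for some $t\sim n$. Let $\ep\in(0,1/2)$ and $k=\lfloor(1-\ep)K\rfloor$. On the event $\{\tau_k=t'\}$, the density of the law of the first $k$ trees with respect to their unconditioned law is
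\[
\PP[\tau_{K-k}=t-t']\,/\,\PP[\tau_K=t].
\]
By~\eqref{eqn-tau}, this is bounded. When $t'/n\to u\neq1$, it converges to $q_{\ep r}(1-u)/q_r(1)$, read as $0$ if $u>1$. This is the density of the conditioned Brownian motion $X$, stopped at the time $u$ when it hits $-(1-\ep)r$, with respect to unconditioned Brownian motion. The law of the last $K-k$ trees likewise has a bounded density, and the bound does not depend on $\ep$. So their rescaled total size, heights, and relative labels are small with high probability when $\ep$ is small. It follows that $(H^n,I^n,W^n)$ converges in law to the conditioned triple, jointly with the skeleton.

The root of each tree has label within $\frac12$ of the label of its link or node. On $G$ we therefore get the joint convergence of $Z^n$ to $Y\circ\gamma\circ I+W=Z$.

\emph{Step 4: black clusters.} On $E_n$ there are at most $n$ crowns. Under $\PP_{\fs,m}$, consider the event that one of the first $n$ crowns sampled, or some run of consecutive black links, has size more than $(\log n)^2$. Its probability decays faster than any power of $n$. In the regime of Step 2, $E_{\rm lab}\cap E_n$ has polynomially small probability, so this event remains unlikely after conditioning.

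Outside this event, each link is within $(\log n)^2$ steps of a white link, and a white link is the root of one tree on each side. Together with $G$, this gives the second assertion, with an error which tends to zero in probability, uniformly in the point. Furthermore, $v_i$ and $v_{i+1}$ are equal or are joined by a simple path with black inner vertices. Such a path meets at most two crowns and $O(1)$ runs of black links, so $R_n\preceq(\log n)^2$. The Skorokhod representation theorem now gives the coupling.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-general}}
\label{sec-metric}

We work in the coupling of Lemma~\ref{lem-encoding} and set $D_n(s,t):=\lambda_nd_{T^1_n}(v_{\lfloor Ms\rfloor},v_{\lfloor Mt\rfloor})$.

\begin{lem}\label{lem-upper}
Almost surely, $D_n\leq D^\circ+o(1)$ uniformly and $\limsup_nD_n\leq D^*$.
\end{lem}

\begin{proof}
The white corners of the mobile, in contour order, form a subsequence of $(v_i)$. The only extra terms are the returns to a parent between two children in the same crown, and no two extra terms are consecutive. Consecutive terms have labels differing by at most $1$. So the bound in part 2 of Proposition~\ref{prop-bdg} holds for the sequence $(v_i)$, with an additional error of $2R_n+O(1)$. This proves the first claim.

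Fix an outcome. By the first claim and the triangle inequality, the functions $D_n$ are asymptotically equicontinuous. Let $D$ be any subsequential uniform limit. It is a continuous pseudometric with $D\leq D^\circ$. It remains to show that $D(s,t)=0$ when $s\approx t$.

Suppose first that $X_s=X_t$ and $X>X_s$ on $(s,t)$. Fix $u\in(s,t)$ and $0<\ep<H_u-H_s$. Consider the last visit before $u$ and the first visit after $u$ to generation $\lceil2\sqrt{n/3}\,(H_s+\ep)\rceil$. These are visits to the same vertex. Passing to a limit gives $s'\in[s,u]$ and $t'\in[u,t]$ with $H_{s'}=H_{t'}=H_s+\ep$ and $D(s',t')=0$. As $\ep\to0$ we have $s'\to s$ and $t'\to t$, so $D(s,t)=0$. The local minima of $X$ are a.s.\ distinct, so any interval as in the first case of~\eqref{eqn-glue} is a union of at most two intervals of this kind. This settles the first case.

Now let $r,r'$ be as in part 2 of Lemma~\ref{lem-encoding}. The starting times of the two trees have limit points $s',t'$ with $H_{s'}=H_{t'}=0$, $I_{s'}=r$, $I_{t'}=r'$, and $D(s',t')=0$. Any two zeros of $H$ with the same value of $I$ fall under the first case. Finally, the relation $\gamma(r)=\gamma(r')$ is generated by the pairs just considered and the pair $(0,2|\sigma|)$, for which we use $D^\circ(0,1)=0$. This settles the second case.
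\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-general}]
Each non-root vertex of a white tree is the child endpoint of exactly two steps $(v_i,v_{i+1})$. This accounts for all but $O(K)=o(n)$ of the steps and of the vertices of $T^1_n$. Hence, for a uniform time $U$, the vertex $v_{\lfloor MU\rfloor}$ can be coupled with a uniform vertex of $T^1_n$ so that they are within distance $R_n$ with probability $1-o(1)$.

The marked vertex $v_*$ is also uniform given $T^1_n$. So $D_n(U,U')$ has the same limit in law as $\lambda_nd_{T^1_n}(v_*,v_{\lfloor MU\rfloor})$. By Proposition~\ref{prop-bdg}, this limit is $Z_U-\min Z$. Now~\eqref{eqn-reroot} shows that
\[
\EE\big[\arctan D^*(U,U')-\arctan D_n(U,U')\big]\to0 .
\]
By Lemma~\ref{lem-upper}, the negative part of the integrand tends to zero a.s. So the integrand tends to zero in $L^1$. By asymptotic equicontinuity, $\sup|D_n-D^*|\to0$ in probability.

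Pair $v_{\lfloor Mt\rfloor}$ with the image of $t$ in $\fS$, and treat $v_*$ like one of its neighbors. The distortion of this correspondence tends to zero. It supports a coupling of the measure on $\fS$ with the law of $v_{\lfloor MU\rfloor}$, which is close to $\mu_{T^1_n}$ by the first paragraph. This proves the GHP convergence.

It remains to bound the systole. The number of rooted triangulations of genus $h$ and size $n$ is $O(n^{5(h-1)/2}\rho_1^{-n})$. For $h\geq1$ this follows from Lemma~\ref{lem-encoding}, and for $h=0$ it is classical (see~\cite{Kri07}). If $\sys(T)=j\leq2$, cut $T$ along a non-contractible simple cycle of length $j$. Fill each of the two holes with $j$ triangles around a new vertex, and mark an oriented edge at each hole to remember the gluing. We obtain either a rooted triangulation of genus $g-1$ with a second marked edge, or two rooted triangulations whose genera are positive and sum to $g$. The total size is $n+j$. In both cases the number of possibilities is
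\[
O\big(n^{5(g-2)/2+1}\rho_1^{-n}\big)=O\big(n^{\beta-1/2}\rho_1^{-n}\big).
\]
Since $b_1(n)\sim cn^\beta$, we get $\PP[\sys(T^1_n)\leq2]\preceq n^{-1/2}$.
\end{proof}

\section{Pruning triangulations}
\label{sec-pruning}

In this section we construct the cores and find their laws. The substitutions involved are classical for planar maps~\cite{Tut62,BFSS01}, and we carry them out in the universal cover. We also prove a deterministic lemma which compares the natural measures on a triangulation.

\subsection{Cores and pieces}
\label{sec-cores}

A \emph{lens} is a triangulated $2$-gon which consists of a triangulated $1$-gon attached at one of the two boundary vertices, together with the single triangle around it. We use three kinds of pieces.
\begin{itemize}
\item A \emph{$1$-piece} is a single edge, or a finite string of lenses glued side by side between two vertices.
\item A \emph{$2$-piece} is a single edge, or a loopless triangulation of the $2$-gon.
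\item A \emph{$3$-piece} is a simple triangulation of the triangle, possibly with a single face.
\end{itemize}
The boundary vertices of a piece are labeled. Its \emph{volume} is its number of inner vertices. Its \emph{depth} is the largest distance from one of its vertices to its boundary.

The \emph{slots} of $C\in\cT^{i+1}$ are its edges if $i\in\{1,2\}$ and its faces if $i=3$. There are $s_i|C|$ of them, where $s_1=s_2=3$ and $s_3=2$.

\begin{lem}\label{lem-subst}
Let $i\in\{1,2,3\}$. Substituting an $i$-piece into each slot of some $C\in\cT^{i+1}$ gives an element of $\cT^i$, and each $T\in\cT^i$ has exactly one decomposition of this form. The metric $d_C$ is the restriction of $d_T$ to $V(C)$, and $\sys(C)=\sys(T)$.
\end{lem}

\begin{proof}
Each cycle of length $i$ in $\widetilde T$ bounds a disk in the plane. These cycles form finitely many orbits under the deck group, so the number of faces in such a disk is bounded. Hence each such disk lies in a maximal one. The deck group is torsion-free and acts freely, so none of its non-trivial elements preserves a non-empty finite set of vertices. Consequently, if an invariant family of disks bounded by cycles has disjoint interiors, then each of these interiors projects injectively to $\Sigma$. The operations below therefore descend to $\Sigma$.

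\emph{The case $i=1$.} Two loops meet in at most one point, so their disks are nested or have disjoint interiors. Let $e$ be a maximal loop, let $f$ be the face adjacent to it on the outside, and let $e',e''$ be the other sides of $f$. If $e'=e''$, then the closure of $f$ is a compact set whose frontier lies in $e$. This is impossible, as $f$ is outside $e$. If $e'$ and $e''$ are distinct loops, then the bounded face $f$ lies inside one of them, and so does $e$. This contradicts maximality. So $e',e''$ form a $2$-cycle. The face $f$ lies inside this cycle, which therefore bounds a lens.

The lenses of distinct maximal loops have disjoint interiors, and lenses which share edges form finite strings. Collapse each maximal string to a single edge. The result has no loops.

\emph{The case $i=2$.} Two $2$-cycles with different vertex sets meet in at most one point. All edges joining two given vertices lie in the disk bounded by the two outermost ones. So distinct maximal disks have disjoint interiors and no common edge. Collapse each to a single edge. The result has no multiple edges.

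\emph{The case $i=3$.} Since $\widetilde T$ is simple, two distinct $3$-cycles are disjoint, or meet in one vertex, or meet in one edge. In each case their disks are nested or have disjoint interiors. So the maximal disks tile the plane. After erasing their interiors, every $3$-cycle bounds a face.

Conversely, substitute $i$-pieces into the slots of $C\in\cT^{i+1}$. Every cycle of length at most $i$ in the lift then lies in a single piece. So the result is in $\cT^i$, and the construction above recovers $C$ and the pieces.

For the last claim, note that the boundary vertices of a piece are pairwise adjacent. An excursion of a path into a piece can thus be replaced by at most one edge of $C$, without changing the homotopy class or increasing the length.
\end{proof}

We set $\Core_{i+1}(T):=C$ in the setting of Lemma~\ref{lem-subst}, and define the deeper cores by iteration.

\subsection{The law of the core}

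Let $P_i(x)$ be the generating function of $i$-pieces by volume. Then $P_1=1/(1-2P_0)$, where $P_0$ counts triangulations of the $1$-gon by inner vertices. By~\cite{Kri07,Mul65,Tut62},
\begin{equation}\label{eqn-coeff}
P_0=\sum_{k\geq1}\frac{2\cdot4^{k-1}(3k-3)!!}{k!\,(k+1)!!}x^k,\quad
P_2=\sum_{k\geq0}\frac{2^{k+1}(3k)!}{k!\,(2k+2)!}x^k,\quad
P_3=\sum_{k\geq0}\frac{2\,(4k+1)!}{(k+1)!\,(3k+2)!}x^k .
\end{equation}
For $h\in[0,1/4]$, put
\[
x_1=\frac{h}{(1+8h)^{3/2}},\qquad x_2=\frac h{(1+2h)^3},\qquad x_3=h(1-h)^3,\qquad x_4=\frac{h(1-2h)^2}{(1-h)^3}.
\]
Each $x_i$ increases from $0$ to $\rho_i$. By Lagrange inversion,~\eqref{eqn-coeff} is equivalent to
\[
P_1(x_1)=\frac{\sqrt{1+8h}}{1+2h},\qquad P_2(x_2)=(1+2h)(1-h),\qquad P_3(x_3)=\frac{1-2h}{(1-h)^3}.
\]
In particular, $x_{i+1}=x_iP_i(x_i)^{s_i}$ and $\rho_{i+1}=\rho_iP_i(\rho_i)^{s_i}$.

A \emph{Boltzmann $i$-piece} is an $i$-piece sampled with probability $\rho_i^{\rm volume}/P_i(\rho_i)$. The function
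\[
F_i(z):=z\big(P_i(\rho_iz)/P_i(\rho_i)\big)^{s_i}
\]
is the probability generating function of one plus the total volume of $s_i$ independent Boltzmann $i$-pieces. The mean $F_i'(1)$ is the limit of $d\log x_{i+1}/d\log x_i$ as $h\uparrow1/4$. For $i=1,2,3$ this derivative equals $\frac{1+8h}{1+2h}$, $\frac{1+2h}{1-h}$, and $\frac1{1-2h}$, so $F_i'(1)=2$ in each case.

For $i<j$, let $S^{i,j}$ be the random walk started from $0$ whose step generating function is $F_{j-1}\circ\dots\circ F_i$. Its steps have mean $2^{j-i}$.

\begin{lem}\label{lem-law}
For $1\leq i<j\leq4$ we have $b_i(n)=\sum_kb_j(k)\PP[S^{i,j}_k=n]$. When $b_i(n)>0$,
\begin{equation}\label{eqn-core-size}
\PP\big[|\Core_j(T^i_n)|=k\big]=\frac{b_j(k)\,\PP[S^{i,j}_k=n]}{b_i(n)} ,
\end{equation}
and given this event the core has the law of $T^j_k$. If $j=i+1$ and we root the core uniformly, then given the rooted core, the pieces are independent Boltzmann $i$-pieces conditioned to have total volume $n-k$.
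\end{lem}

\begin{proof}
Let $j=i+1$. A root of the core orders and orients its slots. By Lemma~\ref{lem-subst}, elements of $\cT^i$ with a rooted core of size $k$ are in bijection with pairs consisting of a rooted element of $\cT^{i+1}$ of size $k$ and a list of $s_ik$ pieces. The size of the triangulation is $k$ plus the total volume. The group $\Aut T$ acts freely on the $6k$ oriented edges of the core, so $T$ corresponds to $6k/|\Aut T|$ pairs. Thus each pair has weight $\rho_i^n/(6k)$ in~\eqref{eqn-b}. This is $\rho_{i+1}^k/(6k)$ times the Boltzmann probability of the list, which gives all of the claims. The general case follows by composition.
\end{proof}

\subsection{Comparing vertices, edges, and faces}

Pieces are attached to edges or faces, whereas $\mu_T$ counts vertices. Choose an incident vertex for each edge and each face of $T$. Let $\mu_T^{\rm e}$ and $\mu_T^{\rm f}$ be the resulting images on $V(T)$ of the uniform probability measures on edges and on faces.

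\begin{lem}\label{lem-measures}
Let $|T|=n$, let $L\geq1$ be an integer, and let $\mu',\mu''\in\{\mu_T,\mu_T^{\rm e},\mu_T^{\rm f}\}$. For $Q\subset V(T)$, write $Q^L$ for the set of vertices within distance $L$ of $Q$. Then $\mu'(Q)\leq\mu''(Q^L)+O(1/L+1/n)$.
\end{lem}

\begin{proof}
We may assume that $Q\neq\emptyset$ and $Q^L\neq V(T)$. Call a face \emph{mixed} for a set of vertices if it has vertices both inside and outside the set. A face is mixed for at most one of $Q^0,\dots,Q^{L-1}$. So one of these sets, say $\Lambda$, has $j\leq2n/L$ mixed faces.

In each mixed face, join the midpoints of the two sides which leave $\Lambda$. These arcs form at most $j$ disjoint closed curves. They split $\Sigma$ into two possibly disconnected surfaces, all of whose components have boundary. Both have Euler characteristic at most $j$, and the two characteristics sum to $2-2g$, so both are $O(j+1)$.

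The surface containing $\Lambda$ retracts onto the complex formed by $\Lambda$ and the $e_\Lambda$ edges and $f_\Lambda$ faces which have all of their vertices in $\Lambda$. Hence $|\Lambda|-e_\Lambda+f_\Lambda=O(j+1)$. Counting sides gives $0\leq2e_\Lambda-3f_\Lambda\leq j$. It follows that $f_\Lambda=2|\Lambda|+O(j+1)$ and $e_\Lambda=3|\Lambda|+O(j+1)$. Only $j$ faces and $j$ edges meet both $\Lambda$ and its complement, so each of the three measures gives $\Lambda$ mass $|\Lambda|/n+O((j+1)/n)$. Since $Q\subset\Lambda\subset Q^L$, the lemma follows.
\end{proof}

\section{Comparing different random sizes}
\label{sec-tauber}

By Lemma~\ref{lem-law}, the expectation of a function of the irreducible core of $T^i_n$ is an average of one sequence against the kernel $\PP[S^{i,4}_k=n]$. In this section we show that the asymptotics of such an average for one kernel determine its asymptotics for the others.

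\subsection{Estimates for the size walks}

\begin{defn}
A probability generating function $F$ with $F(0)=0$ and integer mean is \emph{admissible} if the following hold on the closed unit disk. Away from $z=1$, we have $|F|<1$ and $F''$ is continuous. As $z\to1$, we have $F''(z)\sim c(1-z)^{-1/2}$ for some $c>0$. A random walk is admissible if its step generating function is.
\end{defn}

\begin{lem}\label{lem-walk}
Each walk $S^{i,j}$ is admissible. If $S$ is admissible with mean step $\kappa$, then
\begin{equation}\label{eqn-llt}
\sup_n\Big|k^{2/3}\PP[S_k=n]-\varphi\Big(\frac{n-\kappa k}{k^{2/3}}\Big)\Big|\to0\quad\text{as }k\to\infty,
\end{equation}
where $\varphi$ is a continuous, strictly positive probability density whose Fourier transform has no zeros. Moreover, for all $k,n\geq1$,
\begin{equation}\label{eqn-llt-bound}
\PP[S_k=n]\preceq\frac{k^{2/3}}{k^{4/3}+(n-\kappa k)^2}.
\end{equation}
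\end{lem}

\begin{proof}
By~\eqref{eqn-coeff} and Stirling's formula, the coefficients of $P_0(\rho_1z)$, $P_2(\rho_2z)$, and $P_3(\rho_3z)$ are of the form $ck^{-5/2}+O(k^{-7/2})$. So the second derivative of each is $c(1-z)^{-1/2}$ plus a function which is continuous on the closed disk. We have $2P_0(\rho_1)<1$, and the coefficients of $z$ and $z^2$ in each $F_i$ are positive. Hence each $F_i$ is admissible. The formula $(F\circ G)''=(F''\circ G)(G')^2+(F'\circ G)G''$ shows that compositions of admissible functions are admissible.

For admissible $F$, let $\psi(t)=e^{-\mathrm i\kappa t}F(e^{\mathrm it})$, which is $2\pi$-periodic. Integrating the asymptotics of $F''$ twice gives $\psi(t)=1+(c+o(1))(-\mathrm it)^{3/2}$. So~\eqref{eqn-llt} is Gnedenko's local limit theorem, where $\varphi$ is the $3/2$-stable density with Fourier transform $\exp(c(-\mathrm it)^{3/2})$. On $[-\pi,\pi]$ we have
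\[
|\psi(t)|\leq e^{-c|t|^{3/2}},\qquad|\psi'(t)|\preceq|t|^{1/2},\qquad|\psi''(t)|\preceq|t|^{-1/2}.
\]
Fourier inversion gives $\PP[S_k=n]\preceq k^{-2/3}$. Integrating by parts twice in the inversion formula gives
\[
(n-\kappa k)^2\,\PP[S_k=n]\preceq\int_{-\pi}^\pi|(\psi^k)''|\,dt\preceq\int_{-\pi}^\pi\big(k^2|t|+k|t|^{-1/2}\big)e^{-ck|t|^{3/2}}dt\preceq k^{2/3}.
\]
These two bounds yield~\eqref{eqn-llt-bound}.
\end{proof}

\subsection{A Tauberian theorem}

We use Wiener's theorem~\cite[Chapter~9]{Rud91} in the following form. If $\varphi\in L^1(\mathbb R)$ has a Fourier transform with no zeros, and $u$ is bounded and continuous with $u*\varphi=0$, then $u=0$.

\begin{prop}\label{prop-tauber}
Let $(a(k))_{k\geq1}$ be a non-negative sequence, let $\alpha\geq0$, and let $S$ be an admissible walk with mean step $\kappa$. For real $m\geq1$, define the measure
\[
\nu_m:=m^{-\beta-2/3}\sum_ka(k)\,\delta_{(k-m)/m^{2/3}} .
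\]
The following are equivalent.
\begin{enumerate}
\item[(i)] $\kappa\,(n/\kappa)^{-\beta}\sum_ka(k)\PP[S_k=n]\to\alpha$ as $n\to\infty$.
\item[(ii)] $\nu_m\to\alpha\Leb$ vaguely on $\mathbb R$ as $m\to\infty$.
\end{enumerate}
In particular, if (i) holds for one admissible walk, then it holds for all of them, with the same $\alpha$. In this case,
\begin{equation}\label{eqn-tail}
\lim_{R\to\infty}\limsup_{n\to\infty}\ n^{-\beta}\sum_{k:\,|n-\kappa k|>Rn^{2/3}}a(k)\PP[S_k=n]=0 .
\end{equation}
\end{prop}

\begin{proof}
Either condition implies that
\begin{equation}\label{eqn-window}
\sum_{|k-m|\leq m^{2/3}}a(k)\preceq m^{\beta+2/3}\qquad\text{for all }m\geq1 .
\end{equation}
This is clear for (ii). For (i), take $n=\lfloor\kappa m\rfloor$. By~\eqref{eqn-llt} and the positivity of $\varphi$, we have $\PP[S_k=n]\geq cm^{-2/3}$ for all $k$ in the sum when $m$ is large, and~\eqref{eqn-window} follows because $a\geq0$.

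Assume~\eqref{eqn-window}. Fix $y\in\mathbb R$ and let $n=\lfloor\kappa(m+ym^{2/3})\rfloor$. We estimate the terms of $\sum_ka(k)\PP[S_k=n]$ with $k$ far from $m$, allowing constants to depend on $y$. The steps of $S$ are at least $1$, so only $k\leq n$ contributes.

Cover each dyadic interval by windows as in~\eqref{eqn-window}. Since $\beta+5/3>0$, this gives $\sum_{k\leq m}a(k)k^{2/3}\preceq m^{\beta+5/3}$. By~\eqref{eqn-llt-bound}, the terms with $k\leq m/2$ therefore contribute $O(m^{\beta-1/3})$.

For $k=m+xm^{2/3}$ in $[m/2,n]$, the bound~\eqref{eqn-llt-bound} is $O(m^{-2/3}/(1+x^2))$. In this range $\nu_m$ has bounded mass on each unit interval, by~\eqref{eqn-window}. So the terms in this range with $|x|>R$ contribute $O(m^\beta/R)$. Taking $y=0$, these two estimates prove~\eqref{eqn-tail}.

By~\eqref{eqn-window}, each sequence $m\to\infty$ has a subsequence along which $\nu_m$ converges vaguely to some $\nu$, and $\sup_x\nu([x,x+1])<\infty$. We use~\eqref{eqn-llt} for bounded $x$ and the preceding estimates for the remaining terms. Along the subsequence we obtain, for every $y$,
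\begin{equation}\label{eqn-conv}
m^{-\beta}\sum_ka(k)\PP[S_k=n]\to\int\varphi(\kappa(y-x))\,\nu(dx).
\end{equation}
If (ii) holds, the right side equals $\alpha/\kappa$, and (i) follows by taking $m=n/\kappa$ and $y=0$.

If (i) holds, then~\eqref{eqn-conv} says that $(\nu-\alpha\Leb)*\varphi(\kappa\,\cdot)=0$. For continuous $\chi$ with compact support, the function $u=(\nu-\alpha\Leb)*\chi$ is bounded and continuous, and $u*\varphi(\kappa\,\cdot)=0$. Wiener's theorem gives $u=0$. Since $\chi$ is arbitrary, $\nu=\alpha\Leb$. This holds for every subsequential limit, which proves (ii).
\end{proof}

As a first application we locate the sizes of the cores. This requires no enumeration of irreducible triangulations.

\begin{lem}\label{lem-sizes}
For each $i\in\{1,2,3\}$ there is $c_i>0$ with $b_i(n)\sim c_in^\beta$. For $i<j\leq4$, the random variables $n^{-2/3}\big(|\Core_j(T^i_n)|-2^{i-j}n\big)$ are tight.
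\end{lem}

\begin{proof}
By Proposition~\ref{prop-general} and Lemma~\ref{lem-law}, condition (i) holds for $a=b_4$ and $S=S^{1,4}$, with some $\alpha>0$. So it holds for $S^{2,4}$ and $S^{3,4}$, which gives the first claim. The first claim says in turn that (i) holds for $a=b_j$ and $S=S^{i,j}$. The second claim now follows from~\eqref{eqn-core-size} and~\eqref{eqn-tail}.
\end{proof}

\section{Proofs of Theorems~\ref{thm-core} and~\ref{thm-fixed}}
\label{sec-conclusion}

\subsection{Comparing a triangulation with its core}

In this subsection we fix $i\in\{1,2,3\}$. Let $\widehat T_n$ be a random element of $\cT^i$ which, given its size $N_n$, has the law of $T^i_{N_n}$. We assume that $N_n/n$ converges in probability to a constant $\theta>0$. Let $C_n=\Core_{i+1}(\widehat T_n)$.

To show that the pieces of $\widehat T_n$ disappear in the limit, we need the estimate
\begin{equation}\label{eqn-depth}
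\PP[\text{a Boltzmann $i$-piece has depth}>t]=o(t^{-4})\qquad\text{as }t\to\infty .
\end{equation}
As in~\cite{GM19}, we deduce that the pieces are small from the convergence of the unpruned map. Since~\eqref{eqn-depth} does not involve $N_n$, we can prove it with one sequence of sizes and then apply it to another.

\begin{prop}\label{prop-compare}
In the above setting, the following hold.
\begin{enumerate}
\item If $[\widehat T_n]_{n^{-1/4}}$ converges in law to a space whose measure has full support, then~\eqref{eqn-depth} holds.
\item Suppose that~\eqref{eqn-depth} holds and that one of $[\widehat T_n]_{n^{-1/4}}$ and $[C_n]_{n^{-1/4}}$ converges in law. Then the GHP distance between them tends to zero in probability.
\end{enumerate}
\end{prop}

For the proof we compare the pieces of $\widehat T_n$ with independent ones. Condition on $N_n=N$ and on the uniformly rooted core, of size $k$. By Lemma~\ref{lem-sizes}, for large $R$ and $n$ the event
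\begin{equation}\label{eqn-typical}
\theta n/2\leq N\leq2\theta n,\qquad|N-2k|\leq Rn^{2/3}
\end{equation}
has probability as close to $1$ as we like. Divide the slots into $k$ groups of $s_i$ slots each.

\begin{lem}\label{lem-rn}
Assume~\eqref{eqn-typical} with $n$ large, and fix $k'\leq\lceil k/2\rceil$ of the groups. The conditional law of the pieces in these groups has a density with respect to the law of independent Boltzmann pieces. This density is bounded above by a constant depending only on $R$ and $\theta$. On the event that the total volume of these pieces is within $R'n^{2/3}$ of $k'$, it is bounded below by a positive constant depending only on $R$, $R'$, and $\theta$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem-law}, when the total volume is $v$ the density equals
\[
\PP[S^{i,i+1}_{k-k'}=N-k'-v]\,/\,\PP[S^{i,i+1}_k=N].
\]
Both bounds follow from~\eqref{eqn-llt} with $\kappa=2$, since $\varphi$ is bounded, continuous, and positive.
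\end{proof}

The volume of a Boltzmann piece has finite mean. So the largest volume among $O(n)$ independent pieces is $o(n)$ in probability. Applying Lemma~\ref{lem-rn} to each half of the groups, we get
\begin{equation}\label{eqn-maxvol}
n^{-1}\cdot\big(\text{largest volume of a piece of }\widehat T_n\big)\to0\quad\text{in probability}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop-compare}]
For the first part, suppose that~\eqref{eqn-depth} fails. Then there are $\ep>0$ and a sequence $t\to\infty$ along which the probability in~\eqref{eqn-depth} is at least $\ep t^{-4}$. Take $n=\lceil t^4\rceil$, and choose $R$ so that~\eqref{eqn-typical} has probability at least $1/2$.

Among $k'=\lfloor k/2\rfloor$ groups of independent pieces, some piece has depth more than $t$ with probability bounded away from zero. By~\eqref{eqn-llt}, this remains true if we also require the total volume to be within $R'n^{2/3}$ of $k'$, provided $R'$ is large. The lower bound in Lemma~\ref{lem-rn} now shows that $\widehat T_n$ has a piece of depth more than $t$ with probability bounded away from zero. The inner vertices of such a piece contain a ball of $\widehat T_n$ of radius $t$. By~\eqref{eqn-maxvol}, the mass of this ball tends to zero in probability. But $t\sim n^{1/4}$, and GHP convergence to a compact space with a measure of full support implies that the smallest mass of a ball of this radius is bounded below in probability. This is a contradiction.

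For the second part, apply the upper bound in Lemma~\ref{lem-rn} to each half of the groups. With~\eqref{eqn-depth} and a union bound, it shows that the largest depth of a piece is $o(n^{1/4})$ in probability. By Lemma~\ref{lem-subst}, $C_n$ is isometrically embedded in $\widehat T_n$. So the rescaled Hausdorff distance between them tends to zero.

It remains to compare the measures. Let $\mu'_n$ be $\mu^{\rm e}_{C_n}$ if $i\leq2$ and $\mu^{\rm f}_{C_n}$ if $i=3$. Move the inner vertices of each piece to the vertex chosen for its slot in the definition of $\mu_n'$. This moves the mass of $\mu_{\widehat T_n}$ by a distance $o(n^{1/4})$.

Fix $\ep>0$. Under either convergence hypothesis, we can partition $V(C_n)$ into a tight number of sets of diameter at most $\ep n^{1/4}$, in a way which depends only on the rooted core. Let $Q$ be one of these sets. Given the rooted core and the multiset of volumes, the volumes are assigned to the slots uniformly at random, by Lemma~\ref{lem-law}. The total volume moved to $Q$ therefore has conditional mean $(N_n-|C_n|)\mu'_n(Q)$. Its conditional variance is at most the sum of the squared volumes, which is $o(n^2)$ in probability by~\eqref{eqn-maxvol}.

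Hence, with probability tending to $1$, the measure $\mu_{\widehat T_n}$ is within Prokhorov distance $2\ep$ of a convex combination of $\mu_{C_n}$ and $\mu'_n$, for the rescaled metric. By Lemma~\ref{lem-measures} with $L=\lceil n^{1/8}\rceil$, the Prokhorov distance between $\mu_{C_n}$ and $\mu'_n$ tends to zero in probability. Since $\ep$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-core}}

\begin{proof}[Proof of Theorem~\ref{thm-core}]
The statement about sizes is contained in Lemma~\ref{lem-sizes}. By Proposition~\ref{prop-general}, $[T^1_n]_{\lambda_n}\to\fS$. Suppose inductively that $[\Core_i(T^1_n)]_{\lambda_n}\to\fS$ for some $i\leq3$. By Lemmas~\ref{lem-law} and~\ref{lem-sizes}, we may apply Proposition~\ref{prop-compare} with $\widehat T_n=\Core_i(T^1_n)$. Its first part gives~\eqref{eqn-depth} for this $i$. Its second part then shows that the GHP distance between $[\Core_i(T^1_n)]_{\lambda_n}$ and $[\Core_{i+1}(T^1_n)]_{\lambda_n}$ tends to zero in probability. This completes the induction and proves the joint convergence.
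\end{proof}

In the course of this proof we have established~\eqref{eqn-depth} for $i=1,2,3$.

\subsection{Proof of Theorem~\ref{thm-fixed}}

The next lemma is the step which removes the randomness of the size.

\begin{lem}\label{lem-transfer}
Let $\Phi:\cT^4\to[0,1]$ and suppose that $\EE[\Phi(\Core_4(T^1_n))]\to\phi$. Then $\EE[\Phi(\Core_4(T^i_n))]\to\phi$ for $i=2,3$.
\end{lem}

\begin{proof}
Let $a(k)=b_4(k)\EE[\Phi(T^4_k)]$, with $a(k)=0$ if $b_4(k)=0$. By Lemma~\ref{lem-law},
\[
\EE[\Phi(\Core_4(T^i_n))]=\frac{\sum_ka(k)\PP[S^{i,4}_k=n]}{\sum_kb_4(k)\PP[S^{i,4}_k=n]} .
\]
For $i=1$, the denominator satisfies condition (i) of Proposition~\ref{prop-tauber} with some constant $\alpha>0$. By hypothesis, the numerator satisfies it with constant $\alpha\phi$. The proposition shows that the same is true for $i=2,3$, so the ratio tends to $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fixed}]
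For $C\in\cT^4$, let $\mathfrak X(C):=[C]_\lambda$ with $\lambda=(3/(8|C|))^{1/4}$. By Theorem~\ref{thm-core}, $\mathfrak X(\Core_4(T^1_n))\to\fS$ in law. Apply Lemma~\ref{lem-transfer} to $\Phi=f\circ\mathfrak X$, where $f$ is any GHP-continuous function with values in $[0,1]$. We find that $\mathfrak X(\Core_4(T^i_n))\to\fS$ in law for $i=2,3$. By Lemma~\ref{lem-sizes}, $n^{-1}|\Core_4(T^i_n)|\to2^{i-4}$ in probability. Hence
\[
[\Core_4(T^i_n)]_{\lambda_{n,i}}\to\fS\quad\text{in law},\qquad\text{where }\lambda_{n,i}:=\Big(\frac{3}{2^{i-1}n}\Big)^{1/4}.
\]
We now apply the second part of Proposition~\ref{prop-compare}. For $i=3$ we apply it to $T^3_n$. For $i=2$ we apply it first to $\Core_3(T^2_n)$ and then to $T^2_n$. This gives $[T^i_n]_{\lambda_{n,i}}\to\fS$, which is the theorem for essentially loopless and essentially simple triangulations.

By Lemma~\ref{lem-subst}, a triangulation has the same systole as its irreducible core. Proposition~\ref{prop-general} and Lemma~\ref{lem-transfer}, applied to the indicator of $\{\sys\leq2\}$, therefore give $\PP[\sys(T^i_n)\leq2]\to0$ for $i=2,3$. Every simple triangulation is essentially simple, and every essentially simple triangulation with systole at least $3$ is simple. So the uniform rooted simple triangulation of size $n$ is $T^3_n$ conditioned on an event whose probability tends to $1$, and it has the same limit. The same reasoning applies to loopless triangulations and $T^2_n$.
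\end{proof}

\end{document}
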